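\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathcal V}
\newcommand{\rr}{\mathfrak r}
\newcommand{\wh}{\widehat}
\newcommand{\es}{\operatorname{es}}
\newcommand{\cp}{\operatorname{cap}}

\title[Tightness for the largest covered disc]{Tightness for the largest disc covered by a planar random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(n)$ be the radius of the largest disc, with arbitrary center, all of whose lattice points are visited by simple random walk on $\Z^2$ in its first $n$ steps. We prove that
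\[
\log R(n)-\tfrac14\log n+\tfrac18\log\log n
\]
is tight. For the walk stopped on leaving a large disc we also determine the right tail up to constants, and give an integral test for the almost sure upper envelope.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_n$ be simple random walk on $\Z^2$ started at the origin, and write $S[0,n]=\{S_0,\dots,S_n\}$ and $D(x,r)=\{w\in\Z^2:|w-x|<r\}$. Set
\begin{equation}\label{Rdef}
R(n)=\sup\{r: D(x,r)\subseteq S[0,n]\text{ for some }x\in\Z^2\}.
\end{equation}
R\'ev\'esz \cite{Re1,Re2} asked how fast $R(n)$ grows. Dembo, Peres and Rosen \cite{DPR} found the exponent:
\begin{equation}\label{DPR}
R(n)=n^{1/4+o(1)}\quad\text{a.s.}
\end{equation}
As far as we know, nothing finer has been proved. Our main result gives the exact order of magnitude.

\begin{theorem}\label{t-tight}
The radius $R(n)$ is of order $n^{1/4}(\log n)^{-1/8}$. That is,
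\[
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\Pb\Big(\frac{R(n)}{n^{1/4}(\log n)^{-1/8}}\notin[\lambda^{-1},\lambda]\Big)=0.
\]
\end{theorem}

We derive this from a sharper estimate at exit times. Let $\tau_N$ be the exit time of $D(0,N)$, and put
\begin{equation}\label{rdef}
\wh R(N)=R(\tau_N),\qquad \rr_N=N^{1/2}(\log N)^{-1/8}.
\end{equation}

\begin{theorem}\label{t-tail}
There are $0<c,C,\lambda_0<\infty$ such that for all large $N$ and all $\lambda_0\le\lambda\le(\log N)^{1/5}$,
\[
c\,\lambda^{-8}\log\lambda\le\Pb\big(\wh R(N)\ge\lambda\rr_N\big)\le C\lambda^{-8}\log\lambda .
\]
\end{theorem}

The range of $\lambda$ is wide enough to sharpen the almost sure statement (\ref{DPR}) as well.

\begin{corollary}\label{c-as}
(a) Let $\psi\ge1$ be nondecreasing. Almost surely,
\[
\limsup_{N\to\infty}\frac{\wh R(N)}{N^{1/2}\psi(N)}=0\text{ or }\infty
\]
according as $\int^\infty\frac{\log\log t}{t\log t}\,\psi(t)^{-8}\,dt$ converges or diverges.

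(b) There is $c>0$ such that for every $\epsilon>0$, almost surely, for all large $n$,
\[
c\,n^{1/4}(\log n)^{-1/8}(\log\log n)^{-1/4}\le R(n)\le n^{1/4}(\log\log n)^{1/2+\epsilon}.
\]
\end{corollary}

The exponent $1/8$ comes from two different corrections. Consider discs of radius $\rho\asymp Ne^{-K}$, and let $T$ count the excursions that the walk makes into such a disc from distance $e\rho$ before time $\tau_N$. Rosen's work on thick points \cite{R} says that the largest value of $\sqrt{2T}$ is $2K-\log K+O(1)$. On the other hand, a given disc becomes covered when $\sqrt{2T}$ reaches $\beta(\rho)+O(1)$, where
\begin{equation}\label{beta}
\beta(\rho)=2\log\rho-\tfrac12\log\log\rho .
\end{equation}
These two quantities agree when $\rho\asymp\rr_N$.

Two things stand between this calculation and a proof. First, a disc with nearly maximal $T$ is selected by a rare event, which could bias the points at which its excursions begin. We can tolerate a bias worth only $O(\sqrt T)$ excursions. Second, about $e^{2j}$ discs have $\sqrt{2T}$ within $j$ of the maximum, and we must rule out that one of them is covered early. Lemma \ref{l-dec} handles both points. It compares the walk, conditioned on its whole radial history, with independent Poisson families of excursions in many smaller discs at once.

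\subsection{Background}
The method is that of \cite{R}, which builds on the work of Belius, Rosen and Zeitouni \cite{BRZ,BRZ2}. The excursion counts around a point form a critical Galton--Watson process, they stay below a barrier, and a first moment restricted by this barrier has the correct order. In \cite{R} this is used to pass from excursion counts to occupation measure. Here it is used to pass from excursion counts to covering. The idea of looking for covered discs among the most frequently visited ones is due to \cite{DPR}, following \cite{DPRZ1,DPRZ2}.

The second term in (\ref{beta}) was found by Belius and Kistler \cite{BK} for Brownian motion on the torus, and by Abe \cite{A} for random walk. Tightness was proved for the sphere in \cite{BRZ}. Louidor and Saglietti proved tightness \cite{LS1} and a limit law \cite{LS2} for wired lattice domains. Limit laws for the torus have recently appeared in \cite{DRZ,Zh}. Our coupling uses the soft local times of Popov and Teixeira \cite{PT}, which were applied to planar excursions in \cite{CGPV,CP}.

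Apart from strong approximation and standard facts about planar random walk \cite{LL}, we quote three results. They are stated as Theorem \ref{t-LS} (from \cite{LS1,LS2}), Theorem \ref{t-R} (from \cite{R}) and Theorem \ref{t-GW} (from \cite{BRZ2,R}).

\subsection{Open problems}
\

1. We do not prove that $\wh R(N)/\rr_N$ converges in law. One expects a Fr\'echet limit of index $8$ with a random scale.

2. Theorem \ref{t-tail} and the integral test should have exact analogues at deterministic times.

3. The exponent of the largest disc covered by each of several independent walks was also found in \cite{DPR}. What is the logarithmic correction?

\subsection{Structure of the paper}
Section \ref{s-exc} contains the estimates for excursion counts. Section \ref{s-cov} bounds the probability of covering a disc given these counts. Section \ref{s-main} combines the two and proves the results above. The decoupling lemma is proved in Section \ref{s-slt}. In Section \ref{s-KMT} we transfer the results of \cite{R} from the sphere to the lattice. The barrier computation is in the Appendix.

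\subsection{Index of notation}
\[
\begin{array}{ll@{\qquad}ll}
R(n) & (\ref{Rdef}) & Y,\ k_y & (\ref{Y})\\
\wh R(N),\ \rr_N & (\ref{rdef}) & \sigma(y),\ T_l,\ p,\ Q_\sigma & \text{Section \ref{s-rad}}\\
\beta & (\ref{beta}) & \alpha_z,\ \GG_y(z,j) & (\ref{alpha}),\ (\ref{Gdef})\\
r_l,\ \rho,\ \gamma,\ \eta & (\ref{par}) & \VV_t,\ \es & \text{Section \ref{s-cov}}\\
\zeta_y,\ \Delta_l,\ \CC_l & (\ref{circ}) & \Gamma,\ \Psi & (\ref{Gamma}),\ (\ref{Psi})
\end{array}
\]

\section{Upper and lower bounds for excursions}\label{s-exc}

Throughout, $N$ is large, $L=\log N$, and $K$ is an integer with $|K-L/2|\le\log L$. Fix a small $r_0>0$, as required in \cite{R}, and set
\begin{equation}\label{par}
r_l=r_0e^{-l},\qquad \rho=Nr_K,\qquad \gamma=2-\frac{\log K}{K},\qquad \eta=N^{-1/3}.
\end{equation}
Thus $\rho=N^{1/2+o(1)}$. Positive constants $c,C$ may change from line to line, and do not depend on $N$ or $K$.

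\subsection{Radial sequences}\label{s-rad}
The results of \cite{R} concern concentric circles on the sphere, so we work with their stereographic images. Identify $\mathbb R^2$ with $\mathbb C$. For $|y|<r_5$ let $\phi_y(w)=(w-y)/(1+\bar yw/4)$, and for $3\le l\le K$ let
\begin{equation}\label{circ}
\zeta_y(w)=\log\frac{r_0}{|\phi_y(w/N)|},\qquad \Delta_l=\{w\in\Z^2:\zeta_y(w)>l\},\qquad \CC_l=\partial\Delta_l .
\end{equation}
Here $\partial$ is the outer vertex boundary. The set $\Delta_l$ consists of the lattice points of a Euclidean disc of radius of order $Nr_l$. The two innermost circles are almost concentric:
\begin{equation}\label{conc}
|w-Ny|=(1+|y|^2/4)\,Nr_l\,(1+O(\eta)),\qquad w\in\CC_l,\quad l\in\{K-1,K\}.
\end{equation}

Let $F$ be the stereographic image of the net $F_K$ of \cite{R}. We take this net to be a maximal separated set, whose mesh is a small fixed multiple of $r_K$. Every point of $\{|w|<r_5\}$ is within distance $r_K$ of $F$. Put
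\begin{equation}\label{Y}
Y=\{y\in F: r_{K-2}\le|y|<r_5\},\qquad k_y=\min\{k:|y|\ge r_k\}.
\end{equation}
For $y\in Y$ we have $6\le k_y\le K-2$, and
\begin{equation}\label{count}
|\{y\in Y:k_y\ge k\}|\le Ce^{2K-2k}.
\end{equation}

Let $\tau(y)$ be the hitting time of $\CC_3$. Then $\tau_{r_6N}\le\tau(y)\le\tau_{r_1N}$. The \emph{radial sequence} $\sigma(y)$ lists the indices of the circles $\CC_l$ visited up to time $\tau(y)$, in order, with consecutive repetitions deleted. It belongs to the set $\Sigma_y$ of nearest neighbor sequences in $\{3,\dots,K\}$ that start at $k_y-1$ or $k_y$ and stop at their first visit to $3$.

For $\sigma\in\Sigma_y$, let $|\sigma|$ be its number of steps and let $T_l=T_l(\sigma)$ be its number of steps from $l-1$ to $l$. Let $p(\sigma)$ be the probability that simple random walk on $\{3,\dots,K\}$, reflected at $K$ and started at $\sigma_0$, follows $\sigma$. We regard $p$ as a measure on $\Sigma_y$, of total mass $2$.

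A path with radial sequence $\sigma$ contains $T_K(\sigma)$ \emph{inner excursions}, each running from $\CC_K$ until it hits $\CC_{K-1}$. The remaining parts of the path are its \emph{outer pieces}. Define a law $Q_\sigma$ by sampling the parts one after another. Each inner excursion is an unconditioned random walk stopped on $\CC_{K-1}$. Each outer piece is a random walk stopped on $\CC_K\cup\CC_3$ and conditioned to follow the corresponding portion of $\sigma$. Sequences of probability zero are ignored.

\begin{lemma}\label{l-rad}
Let $y\in Y$.

(a) From any point of $\CC_l$, $3<l<K$, the walk hits $\CC_{l+1}$ before $\CC_{l-1}$ with probability $\frac12+O(\eta)$.

(b) $\Pb(|\sigma(y)|>L^4)\le e^{-cL^2}$.

(c) If $|\sigma|\le L^4$, then for every event $E$ determined by the path up to time $\tau(y)$,
\begin{equation}\label{PQ}
\Pb(\sigma(y)=\sigma,\,E)\le2p(\sigma)Q_\sigma(E).
\end{equation}

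(d) For $k_y<l\le K$ and $x\ge0$ we have $p(\sqrt{2T_l}\ge x)\le Ce^{-x^2/2l}$. In particular, for all real $s\le\log K$,
\begin{equation}\label{crude}
p\big(\sqrt{2T_K}\ge\gamma K+s\big)\le CK^2e^{-2K-2s}.
\end{equation}
\end{lemma}

\begin{proof}
Between $\CC_{l-1}$ and $\CC_{l+1}$ the function $\zeta_y$ is harmonic, with fourth derivatives $O((Nr_l)^{-4})$. Its discrete Laplacian obeys the same bound. The expected exit time of this annulus is $O((Nr_l)^2)$, and $\zeta_y=l+O(1/\rho)$ on $\CC_l$. Optional stopping gives (a).

By (a), given the past, the radial sequence ends within its next $K^2$ steps with probability at least $c$. This gives (b).

On $\{\sigma(y)=\sigma\}$, the density of $\Pb$ with respect to $Q_\sigma$ is the product of the probabilities of the conditioning events. By (a) it is at most $p(\sigma)(1+C\eta)^{|\sigma|}$, which gives (c).

From $l-1$, simple random walk reaches $l$ before $3$ with probability $1-1/(l-3)$. Hence $p(T_l\ge n)\le2(1-1/(l-3))^{n-1}\le Ce^{-n/l}$. For (\ref{crude}), use
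\begin{equation}\label{tangent}
\frac{(x_+)^2}{2k}\ge\gamma x-\frac{\gamma^2k}{2}\quad(x\in\mathbb R,\ k>0),\qquad \frac{\gamma^2K}{2}\ge2K-2\log K,
\end{equation}
together with $e^{-\gamma s}\le Ce^{-2s}$ for $s\le\log K$.
\end{proof}

\subsection{The barrier}
The extra factor $K^2$ in (\ref{crude}) is removed by the barrier of \cite{R},
\begin{equation}\label{alpha}
\alpha_z(l)=\gamma l+z+\big(l\wedge(K-l)\big)^{1/4}.
\end{equation}
Call $\sigma\in\Sigma_y$ \emph{high} if $\sqrt{2T_K}\ge\gamma K-3\log K$. Call it \emph{$z$-good} if $|\sigma|\le L^4$, if $\sqrt{2T_K}<\gamma K+z$, and if, in case $k_y\le\log K$,
\[
\sqrt{2T_l}<\alpha_z(l)\qquad\text{for all }k_y<l\le K.
\]
For integers $j\ge0$ let
\begin{equation}\label{Gdef}
\GG_y(z,j)=\big\{\sigma\text{ is $z$-good},\ \gamma K+z-j-1\le\sqrt{2T_K}<\gamma K+z-j\big\}.
\end{equation}

\begin{proposition}\label{p-thick}
There are constants $z_0\ge1$ and $c_1,C_1>0$ such that for large $N$ and $z_0\le z\le\log K$,
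\begin{align}
\Pb\big(\exists y\in Y:\ \sigma(y)\text{ is high but not $z$-good}\big)&\le C_1ze^{-2z},\label{good}\\
\Pb\big(\exists y\in Y:\ \sqrt{2T_K(\sigma(y))}\ge\gamma K+z\big)&\ge c_1ze^{-2z}.\label{exist}
\end{align}
\end{proposition}

\begin{lemma}\label{l-first}
For $1\le z\le\log K$ and $0\le j\le3\log K$,
\[
\sum_{y\in Y}p\big(\GG_y(z,j)\big)\le Cz(1+j)e^{-2z+2j}.
\]
\end{lemma}

The proposition is proved in Section \ref{s-KMT} and the lemma in the Appendix.

\section{Excursion counts and covering}\label{s-cov}

Let $M$ be a positive integer and $B=D(0,M)$. To each edge joining $\partial B$ to a vertex $x\in B$ attach an independent Poisson process of rate $1/(4\pi)$ on $(0,\infty)$. Mark each of its points with an independent random walk started at $x$ and stopped on leaving $B$. Let $\VV_t\subseteq B$ be the set visited by the marks of the points in $(0,t]$, with $\VV_t=\emptyset$ for $t\le0$.

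The marks are the excursions of the walk on $B$ with wired boundary, indexed by local time at the boundary. Our $t$ is twice the boundary time of \cite[Section 2.2]{LS1}. Let $t_M=\inf\{t:\VV_t=B\}$, and let $X_M$ be the last vertex that the wired walk visits.

\begin{theorem}[Louidor and Saglietti]\label{t-LS}
The family $\sqrt{t_M}-\beta(M)$ is tight \cite[Theorem 2.1]{LS1}. Moreover, $X_M/M$ converges in law to a random point of the open unit disc \cite[Theorems I and IV]{LS2}.
\end{theorem}

Since $X_M\notin\VV_t$ for $t<t_M$, we can fix $\theta\in[\frac12,1)$ and $s_0<\infty$ such that for all large $M$,
\begin{equation}\label{half}
\Pb\big(D(0,\theta M)\subseteq\VV_t\big)\le\tfrac12\qquad\text{if }\sqrt t\le\beta(M)-s_0 .
\end{equation}

For $w\in A=D(0,\theta M)$, let $\es(w)$ be the probability that a walk from $w$ leaves $B$ before returning to $A$. By time reversal, the marks that first enter $A$ at $w$ occur at rate $\es(w)/\pi$. So the process $(\VV_t\cap A)_{t\ge0}$ can also be generated as follows:
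\begin{equation}\label{entr}
\text{start walks at each $w\in A$ at rate $\es(w)/\pi$, and stop them on leaving $B$.}
\end{equation}

The next lemma is proved in Section \ref{s-slt}.

\begin{lemma}\label{l-dec}
Let $y\in Y$ and $\sigma\in\Sigma_y$, with $|\sigma|\le L^4$ and $m=T_K(\sigma)\le2L^2$. Let $N^{1/3}\le M\le\rho/10$, and let $x_1,\dots,x_k\in\Z^2$ be such that the discs $D(x_i,2M)$ are disjoint and contained in $D(Ny,\rho/2)$. Put $A_i=D(x_i,\theta M)$.

The walk under $Q_\sigma$ can be coupled with independent copies $\VV^i$ of the process $(x_i+\VV_t)\cap A_i$ so that the following holds. For $1\le s\le L$, outside an event of probability at most $Ck\exp\big(-cs^2/\log^2(\rho/M)\big)$,
\[
\VV^i_{2m-sL}\subseteq S[0,\tau(y)]\cap A_i\subseteq\VV^i_{2m+sL}\qquad\text{for all }i .
\]
\end{lemma}

Let $\mathcal E_y$ be the event that $D(Ny,\rho/2)\subseteq S[0,\tau(y)]$. Let $\mathcal E'_y$ be the event that $D(x,\rho/25)\subseteq S[0,\tau(y)]$, where $x$ is a lattice point nearest to $Ny$.

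\begin{proposition}\label{p-cov}
Let $y\in Y$ and $\sigma\in\Sigma_y$, with $|\sigma|\le L^4$ and $m=T_K(\sigma)$.

(a) If $j\ge0$ and $\sqrt{2m}\le\beta(\rho)-j$, then $Q_\sigma(\mathcal E_y)\le Ce^{-3j}$.

(b) For every $\epsilon>0$ there is $s_\epsilon>0$ such that for large $N$, if $\beta(\rho)+s_\epsilon\le\sqrt{2m}\le2L$, then $Q_\sigma(\mathcal E'_y)\ge1-\epsilon$.
\end{proposition}

\begin{proof}
Write $\beta=\beta(\rho)$, so that $L/2\le\beta\le2L$.

(a) We may assume that $j$ exceeds a large constant. Note that $j\le\beta$. Take $M=\lfloor\rho/j\rfloor$, and choose $k$ centers as in Lemma \ref{l-dec} with $cj^2\le k\le j^2$. Then
\[
\beta(M)-s_0\ge\beta-2\log j-1-s_0\ge\beta-j/2,
\]
and
\[
(\beta-j/2)^2-2m\ge(\beta-j/2)^2-(\beta-j)^2\ge j\beta/4\ge jL/8 .
\]
Apply Lemma \ref{l-dec} with $s=j/8$. Outside the exceptional event, $\mathcal E_y$ forces $\VV^i_t=A_i$ for every $i$, where $\sqrt t=\beta(M)-s_0$. By (\ref{half}) and independence,
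\[
Q_\sigma(\mathcal E_y)\le2^{-cj^2}+Cj^2e^{-cj^2/\log^2j}\le Ce^{-3j}.
\]

(b) Take $k=1$, $x_1=x$ and $M=\lfloor\rho/10\rfloor$, so that $A_1\supseteq D(x,\rho/25)$. With $s=s_\epsilon/2$ we have
\[
2m-sL\ge(\beta+2s)^2-sL\ge(\beta+s)^2\ge(\beta(M)+s)^2 .
\]
Hence $1-Q_\sigma(\mathcal E'_y)\le Ce^{-cs^2}+\Pb(\sqrt{t_M}>\beta(M)+s)$. By Theorem \ref{t-LS} this is at most $\epsilon$ when $s$ is large.
\end{proof}

\section{The largest covered disc}\label{s-main}

Suppose that $1\le\rho/\rr_N\le CL^{1/5}$. Then
\[
K=\tfrac12L+\tfrac18\log L-\log(\rho/\rr_N)+O(1),
\]
so $K$ lies in the range allowed in Section \ref{s-exc}. Substituting in (\ref{beta}) gives
\begin{equation}\label{zstar}
z^*:=\beta(\rho)-\gamma K=4\log(\rho/\rr_N)+O(1).
\end{equation}
In particular $z^*\le\frac45\log K+O(1)$. We will show that for $z^*\ge z_0$,
\begin{align}
\Pb\big(\wh R(r_6N)\ge100\rho\big)&\le Cz^*e^{-2z^*},\label{up}\\
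\Pb\big(\wh R(r_1N)\ge\rho/25\big)&\ge cz^*e^{-2z^*}.\label{low}
\end{align}
The admissible values of $\rho$ form a geometric progression of ratio $e$, and $\rr_{r_iN}\asymp\rr_N$ for $i=1,6$. Therefore (\ref{zstar})--(\ref{low}) imply Theorem \ref{t-tail}.

\subsection{The upper bound}
Write $z=z^*$. Suppose that a disc of radius $100\rho$ is covered by time $\tau_{r_6N}$. On the concentric circle of radius $50\rho$ there is a point at distance at least $50\rho$ from the origin. This point lies within $\rho$ of $Ny$ for some $y\in Y$, and then $\mathcal E_y$ occurs.

Discard the event in (\ref{good}), and the event that $|\sigma(y)|>L^4$ for some $y\in Y$. Their total probability is at most $Cze^{-2z}$. Let $J=\lceil2\log K\rceil$. Each $y\in Y$ now satisfies one of the following:
\begin{itemize}
\item $\sigma(y)\in\GG_y(z,j)$ for some $j\le J$;
\item $\beta(\rho)-j-1\le\sqrt{2T_K}<\beta(\rho)-j$ for some $j>J$.
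\end{itemize}
Indeed, if the second alternative fails then $\sigma(y)$ is high, and so it is $z$-good.

We apply (\ref{PQ}) and Proposition \ref{p-cov}(a). For the first alternative we use Lemma \ref{l-first}, and for the second we use (\ref{count}) and (\ref{crude}). The remaining probability that some $\mathcal E_y$ occurs is at most
\[
C\sum_{j\le J}z(1+j)e^{-2z+2j}e^{-3j}+C\sum_{j>J}K^2e^{-2z+2j}e^{-3j}\le Cze^{-2z}.
\]
This proves (\ref{up}).

\subsection{The lower bound}
Fix an integer $d\ge1$ with $C_1(1+d)e^{-2d}\le c_1/4$. Let $\epsilon>0$, to be chosen below, and put $z=z^*+s_\epsilon$. For large $N$ we have $z+d\le\log K$.

Use (\ref{exist}) at $z$ and (\ref{good}) at $z+d$. With probability at least $\frac34c_1ze^{-2z}$ there is $y\in Y$ with
\begin{equation}\label{cand}
\sigma(y)\in\bigcup_{j<d}\GG_y(z+d,j).
\end{equation}
Every such sequence has $\beta(\rho)+s_\epsilon\le\sqrt{2T_K}\le2L$. By (\ref{PQ}), Proposition \ref{p-cov}(b) and Lemma \ref{l-first}, the expected number of $y$ for which (\ref{cand}) holds but $\mathcal E'_y$ fails is at most
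\[
2\epsilon\sum_{j<d}C(z+d)(1+j)e^{-2z-2d+2j}\le C_d\,\epsilon\,ze^{-2z}.
\]
The constant $C_d$ does not depend on $\epsilon$. Choose $\epsilon$ with $C_d\epsilon\le c_1/4$. Then some $\mathcal E'_y$ occurs with probability at least $\frac12c_1ze^{-2z}$. Since $\tau(y)\le\tau_{r_1N}$, this proves (\ref{low}) and completes the proof of Theorem \ref{t-tail}.

\subsection{Deterministic times and the left tail}
Doob's inequality gives $\Pb(\tau_{a\sqrt n}\le n)\le a^{-2}$. Together with the upper bound in Theorem \ref{t-tail}, this controls the right tail in Theorem \ref{t-tight}.

By the lower bound in Theorem \ref{t-tail}, there is $q>0$ with $\Pb(\wh R(N)\ge\rr_N)\ge2q$ for all large $N$. Since $\Eb\tau_N\le4N^2$, the choice $N=\sqrt{qn}/2$ gives $\Pb(\tau_N>n)\le q$. Thus, for some $n_0$,
\[
\Pb\big(R(n)\ge cn^{1/4}(\log n)^{-1/8}\big)\ge q,\qquad n\ge n_0 .
\]
The radius of the largest disc covered during a block of time depends only on the increments in that block. Splitting $[0,n]$ into $k$ blocks, we obtain
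\begin{equation}\label{left}
\Pb\big(R(n)<c(n/k)^{1/4}(\log n)^{-1/8}\big)\le(1-q)^k,\qquad1\le k\le n/n_0 .
\end{equation}
This completes the proof of Theorem \ref{t-tight}.

\subsection{Almost sure behavior}
We prove Corollary \ref{c-as}. Put $\psi_k=\psi(e^k)$. The integral in (a) converges if and only if $\sum_kk^{-1}\psi_k^{-8}\log k<\infty$.

Suppose that it converges. Apply Theorem \ref{t-tail} with $N=e^k$ and $\lambda=\epsilon k^{1/8}\min(\psi_{k-1},k^{1/20})$. The resulting probabilities are summable for every $\epsilon>0$. The Borel--Cantelli lemma and the monotonicity of $\wh R$ show that the limit superior is $0$.

Suppose that it diverges. The series $\sum_kk^{-1}\psi_{k+1}^{-8}\log k$ still diverges when restricted to those $k$ with $\psi_{k+1}\le k^{1/20}$. Follow the walk from time $\tau_{e^k}$ until it has moved a distance $e^k$. For large $k$ this piece ends before $\tau_{e^{k+1}}$. The largest radii covered by these pieces are therefore independent, with the laws of $\wh R(e^k)$. For any $a>0$, apply Theorem \ref{t-tail} with $\lambda=ak^{1/8}\psi_{k+1}$. The second Borel--Cantelli lemma gives $\wh R(e^{k+1})\ge ae^{k/2}\psi_{k+1}$ infinitely often. This proves (a).

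By the law of the iterated logarithm, $n<\tau_N$ for all large $n$ when $N=2\sqrt{n\log\log n}$. So the upper bound in (b) follows from (a) with $\psi(N)=(\log\log N)^{1/4+\epsilon}$. The lower bound follows from (\ref{left}) along $n=2^i$, with $k$ a large multiple of $\log\log n$.

\section{Soft local times and proof of Lemma \ref{l-dec}}\label{s-slt}

In this section the walk has law $Q_\sigma$. The symbol $P_w$ refers to an unconditioned walk started at $w$, and $G$ is the Green's function of $\Delta_{K-1}$. We may assume $m\ge1$.

\subsection{The entrance points}
For $a\in\CC_K$ let $e(a)$ be the $P_a$-probability of hitting $\CC_{K-1}$ before returning to $\CC_K$. Let $\cp=\sum_ae(a)$ and $\nu=e/\cp$. Decomposing at the last visit to $\CC_K$ gives
\begin{equation}\label{lastexit}
\sum_{a\in\CC_K}G(w,a)e(a)=1,\qquad w\in\Delta_K\cup\CC_K .
\end{equation}
Let $w$ be a lattice point nearest to $Ny$. By (\ref{conc}) and the asymptotics of the potential kernel, $G(w,a)=\frac2\pi+O(\eta)$ for all $a\in\CC_K$. Hence $u:=m/\cp$ satisfies
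\begin{equation}\label{u}
|\pi u-2m|\le C\eta m\le1 .
\end{equation}

Let $a_1,\dots,a_m$ be the starting points of the inner excursions. The next lemma shows that the conditioning on $\sigma$ does not bias them.

\begin{lemma}\label{l-mix}
For $f:\CC_K\to[0,1]$ and $|\mu|\le1$,
\[
\Eb\exp\Big(\mu\sum_{n=1}^m\big(f(a_n)-\nu(f)\big)\Big)\le Ce^{C\mu^2L^2}.
\]
\end{lemma}

\begin{proof}
The points $a_n$ form an inhomogeneous Markov chain. Its kernel $\mathsf P_n$ consists of an inner excursion followed by a conditioned outer piece. By Harnack's inequality, the hitting distributions of $\CC_{K-1}$ from any two points of $\CC_K$ are comparable. So each $\mathsf P_n$ contracts total variation distance by a factor $1-c$.

We claim that
\begin{equation}\label{inv}
\nu\mathsf P_n=(1+O(\eta L^4))\,\nu .
\end{equation}
Decompose an inner excursion at its last visit to $\CC_K$, and use (\ref{lastexit}) and the symmetry of $G$. An inner excursion started from $\nu$ then ends at $b$ with probability
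\[
\frac1{\cp}\sum_{a\in\CC_K}P_a\big(\text{hit $\CC_{K-1}$ at $b$ before returning to $\CC_K$}\big).
\]
Suppose that the next outer piece is required to follow a portion $\sigma'$ of $\sigma$ with $q$ steps. By Lemma \ref{l-rad}(a), this has probability $2^{-q}(1+O(\eta L^4))$ from every $b$. Consequently
\[
\nu\mathsf P_n(a')=(1+O(\eta L^4))\,\frac{2^q}{\cp}\,\mathsf W(a'),
\]
where $\mathsf W(a')$ is the sum of $4^{-\text{length}}$ over the following lattice paths. They start on $\CC_K$, end at $a'$, avoid $\CC_K$ in between, and have radial sequence $(K,\sigma')$.

Reverse these paths. This reverses their radial sequence. So $\mathsf W(a')$ is the $P_{a'}$-probability of reaching $\CC_{K-1}$ before returning to $\CC_K$, and then making $q$ prescribed radial steps. Hence $\mathsf W(a')=e(a')2^{-q}(1+O(\eta L^4))$, which proves (\ref{inv}).

It follows that the law of $a_n$ is within $(1-c)^{n-1}+C\eta L^4$ of $\nu$ in total variation. Therefore the mean of $\sum_nf(a_n)$ is $m\nu(f)+O(1)$. By the contraction property, the Doob martingale of this sum has increments bounded by a constant. The lemma follows from Hoeffding's lemma and $m\le2L^2$.
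\end{proof}

\subsection{The coupling}
Let $B_i=D(x_i,M)$ and $\mathbf A=\bigcup_iA_i$. For $w\in A_i$ define $\es(w)$ relative to $A_i$ and $B_i$.

Split each inner excursion into \emph{gaps} and \emph{local paths}. It starts with a gap, and a gap lasts until the walk hits $\mathbf A\cup\CC_{K-1}$. If a gap ends in $A_i$, a local path follows. It lasts until the walk leaves $B_i$, and then a new gap begins. Every gap starts outside $\bigcup_iB_i$, and every visit to $\mathbf A$ before $\tau(y)$ belongs to a local path.

Let $H(b,w)$ be the probability that a gap started at $b$ ends at $w\in\mathbf A$. By reversal it vanishes when $\es(w)=0$, and we ignore such $w$.

We now use the construction of \cite{PT}. For each $w$ take an independent Poisson process of rate $\es(w)/\pi$. Mark its points with independent walks started at $w$ and stopped on leaving the disc $B_i$ that contains $w$. By (\ref{entr}) these define independent processes $\VV^1,\dots,\VV^k$ with the required laws.

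Keep a level $\Gamma(w)$ for each $w$, initially $0$. When a gap starts at $b$, raise all the levels simultaneously, $\Gamma(w)$ at speed $\pi H(b,w)/\es(w)$. At the same time run an independent exponential clock of rate $1-\sum_wH(b,w)$. Stop when a level reaches a new Poisson point or the clock rings.

Given the past, the elapsed time $\xi$ is exponential with mean one. Independently of $\xi$, the point reached belongs to $w$ with probability $H(b,w)$. In that case its mark is used as the next local path. If the clock rings, the inner excursion ends. The gaps, given their outcomes, and the outer pieces are sampled with fresh randomness. The resulting path has law $Q_\sigma$.

At the end,
\begin{equation}\label{Gamma}
\Gamma(w)=\frac{\pi}{\es(w)}\sum_{\text{gaps}}\xi\,H(b,w),
\end{equation}
where $b$ and $\xi$ are the starting point and the elapsed time of the gap. The local paths started at $w$ are exactly the marks of its points in $(0,\Gamma(w)]$. So the inclusions in Lemma \ref{l-dec} hold whenever $\max_w|\Gamma(w)-2m|\le sL$.

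Put $\Lambda=\log(\rho/M)\ge1$. We will prove that for each $i$,
\begin{equation}\label{mgf}
\Eb\exp\Big(\mu\max_{w\in A_i}|\Gamma(w)-2m|\Big)\le Ce^{C\mu^2\Lambda^2L^2},\qquad0\le\mu\le c/\Lambda .
\end{equation}
Lemma \ref{l-dec} follows from Markov's inequality, with $\mu$ a small multiple of $s/(\Lambda^2L)$, and a union bound over $i$.

\subsection{Reduction to a single site}
Fix $i$. Let $g$ be the Green's function of the walk killed on $\mathbf A\cup\CC_{K-1}$. For $v\in B_i\setminus A_i$ put
\begin{equation}\label{Psi}
\Psi(v)=\sum_{\text{gaps}}\xi\,g(b,v),\qquad h(v)=P_v(\text{leave $B_i$ before hitting $A_i$}).
\end{equation}
Both functions are discrete harmonic on $B_i\setminus A_i$, because no gap starts in $B_i$.

Let $A'=D(x_i,\frac{1+\theta}2M)$. Let $q(w,v)$ be the $P_w$-probability of leaving $A'$ at $v$ before returning to $A_i$. Decompose a gap at its last vertex outside $A'$ and reverse the final portion. Together with the Markov property, this gives
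\[
H(b,w)=\sum_{v\in\partial A'}q(w,v)g(b,v),\qquad\es(w)=\sum_{v\in\partial A'}q(w,v)h(v).
\]
Thus $\Gamma(w)$ is a convex combination of the numbers $\pi\Psi(v)/h(v)$, $v\in\partial A'$. Since $h\ge c$ on $\partial A'$, (\ref{u}) yields
\[
\max_{w\in A_i}|\Gamma(w)-2m|\le1+C\max_{v\in\partial A'}|\Psi(v)-uh(v)|.
\]

Let $U$ be the set of lattice points within distance $(1-\theta)M/4$ of the circle $|v-x_i|=\frac{1+\theta}2M$. The exit distribution of a lattice disc of radius $r$, seen from its center, is at most $C/r$ at each point \cite[Lemma 6.3.7]{LL}. Apply this to the harmonic function $\Psi-uh$, and average over radii of order $M$. We obtain
\[
\max_{v\in\partial A'}|\Psi(v)-uh(v)|\le\frac{C}{|U|}\sum_{v\in U}|\Psi(v)-uh(v)| .
\]
By Jensen's inequality, (\ref{mgf}) now follows if we show that for every $v\in U$,
\begin{equation}\label{one}
\Eb e^{\mu(\Psi(v)-uh(v))}\le Ce^{C\mu^2\Lambda^2L^2},\qquad|\mu|\le c/\Lambda .
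\end{equation}

\subsection{Proof of (\ref{one})}
Let $\Psi_n$ be the contribution of the $n$th inner excursion to $\Psi(v)$. For a possible starting point $b$ of a gap, let $f(b)$ be the expected number of visits to $v$ made during gaps by a walk started at $b$ and stopped on $\CC_{K-1}$. Since $|b-v|\ge cM$,
\[
0\le f(b)\le G(b,v)\le C\Lambda .
\]

Within one inner excursion, the starting points of the gaps, with holding times $\xi$, form a continuous time Markov chain. The variable $\Psi_n$ is a nonnegative additive functional of this chain, with potential $f$. Condition on the construction up to the start of the $n$th inner excursion. Then $\Psi_n$ has mean $f(a_n)$, and by Kac's moment formula its $r$th moment is at most $r!(C\Lambda)^r$. Hence
\begin{equation}\label{mart}
\Eb\exp\Big(\mu\sum_{n=1}^m\big(\Psi_n-f(a_n)\big)\Big)\le e^{C\mu^2\Lambda^2m},\qquad|\mu|\le c/\Lambda .
\end{equation}

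It remains to compute $\nu(f)$. A visit to $v$ belongs to a gap exactly when the path, read backwards from that visit, leaves $B_i$ before hitting $A_i$. Reverse the path, stop it on $\CC_{K-1}$, and apply (\ref{lastexit}) at its exit point from $B_i$. With $e=0$ off $\CC_K$, this gives
\[
\sum_{a\in\CC_K}e(a)f(a)=E_v\Big[1_{\{\text{leave $B_i$ before hitting $A_i$}\}}\sum_te(S_t)\Big]=h(v).
\]
So $m\nu(f)=uh(v)$. Now (\ref{one}) follows from (\ref{mart}), Lemma \ref{l-mix} applied to $f/(C\Lambda)$, and the Cauchy--Schwarz inequality. This completes the proof of Lemma \ref{l-dec}. \qed

\section{From the sphere to the lattice}\label{s-KMT}

In the stereographic coordinates of \cite[Sections 6 and 8]{R}, Brownian motion on the sphere is a time change of planar Brownian motion. The map $\phi_y$ is a rotation of the sphere taking $y$ to $0$. So the spherical ball about $y$ of radius $h_l=2\arctan(r_l/2)$ is $\{|\phi_y|<r_l\}$.

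Let $W$ be planar Brownian motion started at $0$, with covariance $\frac t2I$. Let $T^{(i)}_{y,l}$ be the number of its excursions from $\{\zeta_y=l-1\}$ to $\{\zeta_y=l\}$ before it leaves $\{|w|<r_iN\}$. By scaling, the law of these counts does not depend on $N$. The following statements are \cite[Lemma 2.3]{R} with $r^*=h_1$, and the lower bound of \cite[Theorem 1.6]{R} with $r^*=h_6$.

\begin{theorem}[Rosen]\label{t-R}
There is $z_0$ such that for large $K$ and $z_0\le z\le\log K$,
\begin{gather}
\Pb\Big(\exists y\in Y,\ \exists l:\ k_y\le\log K,\ k_y<l\le K,\ \sqrt{2T^{(1)}_{y,l}}\ge\alpha_z(l)\Big)\le Cze^{-2z},\label{R1}\\
\Pb\Big(\max_{y\in F}\sqrt{2T^{(6)}_{y,K}}\ge\gamma K+z\Big)\ge cze^{-2z}.\label{R2}
\end{gather}
\end{theorem}

Define the radial sequence $\sigma^W(y)$ of $W$ using the circles $\{\zeta_y=l\}$, again stopping at level $3$. Then
\begin{equation}\label{sand}
T^{(6)}_{y,l}\le T_l(\sigma^W(y))\le T^{(1)}_{y,l}.
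\end{equation}

\begin{lemma}\label{l-same}
One can couple $S$ and $W$ so that, with probability at least $1-N^{-1/4}$, the following holds for all $y\in Y$: if either of $\sigma(y)$ and $\sigma^W(y)$ is high, then they are equal.
\end{lemma}

\begin{proof}
The sum and difference of the coordinates of $S$ are independent simple random walks. By \cite{KMT} there is therefore a coupling such that, with probability $1-O(1/N)$,
\[
\sup_{t\le N^3}|S_{\lfloor t\rfloor}-W_t|\le C\log N
\]
and $W$ leaves $\{|w|<r_1N\}$ before time $N^3$. We work on this event.

Fix $y\in Y$. Call $[l-\eta,l+\eta]$ the $l$th band, for $2\le l\le K$. Record the successive distinct bands visited by $\zeta_y(W_t)$, up to the first visit to band $2$. This visit occurs before $W$ leaves $\{|w|<r_1N\}$. A \emph{stay} is the time interval from the arrival in one band to the arrival in a different one. Call a stay \emph{clean} if during it $\zeta_y(W_t)$ hits both endpoints of its band.

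We have $|\nabla\zeta_y|\le C/\rho$ on $\{1\le\zeta_y\le K+1\}$, and $\log N/\rho=o(\eta)$. So whenever $S_{\lfloor t\rfloor}\in\CC_l$, the value $\zeta_y(W_t)$ lies in band $l$. Also, $S$ hits $\CC_l$ during every clean stay at $l$. This has two consequences. If all stays are clean, then $\sigma(y)=\sigma^W(y)$. If either of these sequences is high, then so is the sequence of bands.

It remains to bound the probability that the band sequence is high and some stay is not clean. The process $\zeta_y(W_t)$ is a time-changed linear Brownian motion. Given the past, a stay at $l<K$ is followed by each of $l\pm1$ with probability $\frac12+O(\eta)$, and any stay fails to be clean with probability $O(\eta)$.

As in Lemma \ref{l-rad}(b), the band sequence is longer than $L^4$ with probability at most $e^{-cL^2}$. For a given sequence $\sigma$ of length at most $L^4$, the probability of following $\sigma$ with some stay not clean is at most $C\eta L^4p(\sigma)$. Here $p$ refers to the walk absorbed at $2$, for which the proof of (\ref{crude}) is unchanged. Take $s=-3\log K$ in (\ref{crude}) and sum over $y$. The total probability is at most
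\[
Ce^{2K}\big(\eta L^4K^8e^{-2K}+e^{-cL^2}\big)=o(N^{-1/4}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-thick}]
In our range $ze^{-2z}\ge K^{-2}$, so errors of size $N^{-1/4}$ are negligible.

Consider (\ref{good}). Sequences longer than $L^4$ are excluded by Lemma \ref{l-rad}(b). For $k_y\le\log K$ the bound follows from Lemma \ref{l-same}, (\ref{sand}) and (\ref{R1}). By (\ref{count}) there are at most $Ce^{2K}K^{-2}$ points with $k_y>\log K$. By (\ref{PQ}) and (\ref{crude}), these contribute at most $Ce^{-2z}$.

Consider (\ref{exist}). A point $y\in F$ with $T^{(6)}_{y,K}>0$ has $|y|<r_5$. Only $O(1)$ points of $F$ have $|y|<r_{K-2}$. By the argument for (\ref{crude}), each of these realizes the event in (\ref{R2}) with probability at most $CK^2e^{-2K}$. So (\ref{R2}) remains true with $Y$ in place of $F$. Now apply (\ref{sand}) and Lemma \ref{l-same}.
\end{proof}

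\section{Appendix: the barrier estimate}

Let $Z_i$ be the critical Galton--Watson process with offspring law $2^{-k-1}$, $k\ge0$. We use the following special case of \cite[Theorem 9.1(a)]{R}, which is a variant of \cite[Theorem 1.1]{BRZ2}.

\begin{theorem}\label{t-GW}
Let $\sqrt2\le x,x'\le3n$, $x\le a$ and $x'\le a'$, and suppose that $Z_0=x^2/2$ is an integer. The probability that
\[
\sqrt{2Z_i}\le a+(a'-a)\tfrac in+(i\wedge(n-i))^{1/4}\quad\text{for }0<i<n,
\]
and that $\sqrt{2Z_n}\in[x',x'+1]$, is at most
\[
C\,\frac{(1+a-x)(1+a'-x')}{n}\sqrt{\frac{x}{x'n}}\;e^{-(x-x')^2/2n}.
\]
\end{theorem}

\begin{proof}[Proof of Lemma \ref{l-first}]
By (\ref{count}) and (\ref{crude}), the points with $k_y>\log K$ contribute at most $Ce^{-2z+2j}$.

Suppose that $k_y\le\log K$, and put $k=k_y+1$ and $n=K-k$. The radial sequence starts and ends below level $k$. So under $p$, given $T_k$, the counts $Z_i=T_{k+i}$, $0\le i\le n$, form the Galton--Watson process above. We have
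\[
\alpha_z(k+i)\le\gamma(k+i)+z+k+(i\wedge(n-i))^{1/4}.
\]
On $\GG_y(z,j)$ we may therefore apply Theorem \ref{t-GW} with
\[
x=\sqrt{2T_k},\qquad a=\gamma k+z+k,\qquad a'=\gamma K+z+k,\qquad x'=\gamma K+z-j-1 .
\]
By (\ref{tangent}),
\[
e^{-(x'-x)^2/2n}\le e^{-\gamma(x'-x)+\gamma^2n/2}\le CK^2e^{-2K-2z+2j}\,e^{\gamma x-\gamma^2k/2}.
\]
The prefactor in Theorem \ref{t-GW} is at most $C(k+z)(k+j)\sqrt x/K^2$. Split the values of $x$ into unit intervals and use Lemma \ref{l-rad}(d) at level $k$. This gives
\begin{align*}
p\big(\GG_y(z,j)\big)&\le C(k+z)(k+j)e^{-2K-2z+2j}\sum_{i\ge0}\sqrt{i+1}\,e^{-(i-\gamma k)^2/2k}\\
&\le Ck^3z(1+j)e^{-2K-2z+2j}.
\end{align*}
By (\ref{count}), at most $Ce^{2K-2k}$ points $y$ have a given value of $k$. Summing over $k$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} Y. Abe, Second-order term of cover time for planar simple random walk, \emph{J. Theoret. Probab.} 34 (2021), 1689--1747.

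\bibitem{BK} D. Belius and N. Kistler, The subleading order of two dimensional cover times, \emph{Probab. Theory Related Fields} 167 (2017), 461--552.

\bibitem{BRZ2} D. Belius, J. Rosen and O. Zeitouni, Barrier estimates for a critical Galton--Watson process and the cover time of the binary tree, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019), 127--154.

\bibitem{BRZ} D. Belius, J. Rosen and O. Zeitouni, Tightness for the cover time of the two dimensional sphere, \emph{Probab. Theory Related Fields} 176 (2020), 1357--1437.

\bibitem{CGPV} F. Comets, C. Gallesco, S. Popov and M. Vachkovskaia, On large deviations for the cover time of two-dimensional torus, \emph{Electron. J. Probab.} 18 (2013), no. 96.

\bibitem{CP} F. Comets and S. Popov, The vacant set of two-dimensional critical random interlacement is infinite, \emph{Ann. Probab.} 45 (2017), 4752--4785.

\bibitem{DPR} A. Dembo, Y. Peres and J. Rosen, How large a disc is covered by a random walk in $n$ steps?, \emph{Ann. Probab.} 35 (2007), 577--601.

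\bibitem{DPRZ1} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Thick points for planar Brownian motion and the Erd\H{o}s--Taylor conjecture on random walk, \emph{Acta Math.} 186 (2001), 239--270.

\bibitem{DPRZ2} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, \emph{Ann. of Math.} 160 (2004), 433--464.

\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus, arXiv:2610.03555.

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975), 111--131.

\bibitem{LL} G. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LS1} O. Louidor and S. Saglietti, Tightness for the cover time of wired planar domains, arXiv:2406.11034.

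\bibitem{LS2} O. Louidor and S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.

\bibitem{PT} S. Popov and A. Teixeira, Soft local times and decoupling of random interlacements, \emph{J. Eur. Math. Soc.} 17 (2015), 2545--2593.

\bibitem{Re1} P. R\'ev\'esz, \emph{Random Walk in Random and Non-Random Environments}, World Scientific, 1990.

\bibitem{Re2} P. R\'ev\'esz, Clusters of a random walk on the plane, \emph{Ann. Probab.} 21 (1993), 318--328.

\bibitem{R} J. Rosen, Tightness for thick points in two dimensions, \emph{Electron. J. Probab.} 28 (2023). Numbering refers to the arXiv version of March 2022.

\bibitem{Zh} Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.

\end{thebibliography}

\end{document}
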